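\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\bH}{\mathbb H}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\bW}{\mathbb W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\title{Elliptic surfaces dominated by a product of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

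\begin{document}

\begin{abstract}
We determine which complex elliptic surfaces with a section, with $p_g=q=1$
and with nodal singular fibres are dominated by a product of curves. They form
a locus of dimension $7$ in a moduli space of dimension $10$. The curves are
obtained by applying the spin representation of $\Spin(12)$ to a Stokes
matrix. We deduce that a $7$-dimensional family of K3 surfaces is dominated by
products of curves. Its very general member has Picard number $10$ and has
neither real nor complex multiplication.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{schoen} Schoen studies the question, which goes back to Grothendieck
and Serre \cite{GS}, of which varieties are dominated by products. For a
complex surface $X$ it asks for curves $C_1,C_2$ and a dominant rational map
\begin{equation}
\label{dpc}
C_1\times C_2\dashrightarrow X,
\end{equation}
in other words for an isotrivial family of possibly singular curves that
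covers $X$ (for smooth curves see \cite{CG}). Serre found a surface without
such a map. Schoen, building on Deligne \cite{deligneK3}, derives an
obstruction from the Hodge structure of $X$, which excludes for example the
very general surface of degree at least $5$ in $\PP^3$.

If $p_g(X)=1$, then this obstruction vanishes on $H^2(X)$. Indeed Kuga and
Satake \cite{KS} observed that the spin representation turns such a Hodge
structure into one of weight one. For K3 surfaces a proof that their
construction is induced by an algebraic correspondence has been announced in
\cite{openai}. A correspondence is much less than a map, however, and few maps
\eqref{dpc} onto K3 surfaces are known. Isotrivial fibrations and quotients of
Fermat surfaces give examples of small Picard number, but those examples have
complex multiplication. In the absence of real and complex multiplication, the
best results that we know of are due to Paranjape \cite{paranjape} and to
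Ingalls, Logan and Patashnick \cite{ILP}. They concern $4$-dimensional
families of Picard number $16$.

In this paper we answer the question for the elliptic surfaces with $p_g=q=1$
that have a section and only nodal singular fibres. Such a surface is fibred
over an elliptic curve $E$, has twelve singular fibres, and has an equation
\begin{equation}
\label{general}
y^2=x^3+\bigl(a(\wp)+\lambda\wp'\bigr)x+\bigl(b(\wp)+(\mu\wp+\nu)\wp'\bigr).
\end{equation}
Here $\wp$ is the Weierstrass function of $E$, the polynomials $a$ and $b$
have degree at most $2$ and $3$, and $\lambda,\mu,\nu\in\CC$. These surfaces
have $10$ moduli, see \cite{EGW}. We prove that \emph{the surface
\eqref{general} is dominated by a product of curves if and only if
$\lambda=\mu=\nu=0$} (Theorems \ref{main} and \ref{converse}).

As a consequence, \emph{every surface}
\begin{equation}
\label{kthree}
y^2=x^3+a(p,\ell^2)\,x+b(p,\ell^2)
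\end{equation}
\emph{is dominated by a product of curves}, where now $a,b$ are binary forms
of degree $2$ and $3$, and $p,\ell\in\CC[t]$ have degree at most $3$ and $1$.
This is a family of K3 surfaces with $7$ moduli. Its very general member has
Picard number $10$, and the only Hodge endomorphisms of its transcendental
lattice are the scalars (Theorem \ref{Kthree}). We do not decide whether every
projective K3 surface is dominated by a product of curves.

If $X$ is fibred over $E$, a map \eqref{dpc} exhibits the cohomology of the
fibres inside the convolution of two local systems with finite monodromy. This
is the mechanism behind Berger's towers \cite{berger}, where the two factors
are given in advance. Here they have to be found. The Fourier transform turns
convolution into the tensor product of Stokes matrices
\cite{malgrange,KKP,DHMS}. In our case the Stokes matrix is orthogonal, and we
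imitate Kuga and Satake by passing to the spin representation. The main point
is that the resulting local system has finite monodromy. Coverings of
convolution groups have been considered before, on the level of characteristic
cycles, by Kr\"amer \cite{kraemer}. For the converse we apply the argument of
Deligne and Schoen to the convolution group of Kr\"amer and Weissauer
\cite{KW}, using the Hodge cocharacter of Kr\"amer, Lehn and Maculan
\cite{KLM}.

Section \ref{spinors} contains the linear algebra, including the positivity
statement that gives finite monodromy. In Section \ref{line} we construct the
curves over the additive group. In Section \ref{domination} we transplant them
to $E$, first when the singular fibres are close together, and then in general
by specialization. Section \ref{necessity} proves the converse, and Section
\ref{surfaces} treats the K3 surfaces.

\section{Spinors and vanishing cycles}
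\label{spinors}

Let $v_1,\dots,v_n$ be vectors and $u_1,\dots,u_n$ linear forms on a vector
space. Write $v$ for the row of the $v_i$ and $u$ for the column of the $u_i$.
Put $T_i=1-v_iu_i$, and let $U$ be the upper unitriangular matrix with
$U_{ij}=u_iv_j$ for $i<j$. If $v'_j=T_1\cdots T_{j-1}v_j$, then
$T_1\cdots T_j=1-\sum_{i\le j}v'_iu_i$. Therefore
\begin{equation}
\label{coxeter}
v'=vU^{-1},\qquad T_1\cdots T_n=1-vU^{-1}u.
\end{equation}

Fix a unimodular alternating form $\langle\ ,\ \rangle$ on $\ZZ^2$, and let
$T_\delta$ be the transvection $x\mapsto x-\langle\delta,x\rangle\delta$. For
a sequence $\delta_1,\dots,\delta_n$ in $\ZZ^2$ we take $v_i=\delta_i$ and
$u_i=\langle\delta_i,\ \rangle$, and we call $U$ the Seifert matrix of the
sequence. Thus $U-U^t=uv$. A Hurwitz move replaces $(\delta_i,\delta_{i+1})$
by $(T_{\delta_i}\delta_{i+1},\delta_i)$. It preserves $T_1\cdots T_n$ and
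replaces $U$ by a congruent matrix. The same is true for a change of sign of
some $\delta_i$.

We call $(\delta_1,\dots,\delta_6)$ \emph{admissible} if it is equivalent
under these operations to $(\alpha,\beta,\alpha,\beta,\alpha,\beta)$, for a
basis $\alpha,\beta$ of $\ZZ^2$. In that case
$T_1\cdots T_6=(T_\alpha T_\beta)^3=-1$. Fix an admissible sequence, let $P$
be its Seifert matrix, and put $B=P-P^t$. From now on $U$ denotes the Seifert
matrix of
\begin{equation}
\label{twelve}
(\delta'_6,\dots,\delta'_1,\delta_1,\dots,\delta_6),\qquad
\delta'_j=T_1\cdots T_{j-1}\delta_j.
\end{equation}
It acts on $V=\RR^{12}$, whose standard basis we label
$f_6,\dots,f_1,e_1,\dots,e_6$. We write $(\xi,\eta)$ for
$\sum\xi_if_i+\sum\eta_ie_i$ and put $q(\xi,\eta)=\sum\xi_i\eta_i$. The polar
form of $q$ is $x^tJy$, where $J$ exchanges $e_i$ and $f_i$. Since $J^2=1$,
the group $\SO(q)$ is stable under transposition.

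\begin{lem}
\label{orthogonal}
The matrix $U$ has the following properties.
\begin{itemize}
\item[(a)] $U(\xi,\eta)=(P^{-t}(\xi+B\eta),P\eta)$. In particular
$U\in\SO(q)$.
\item[(b)] $U^t=U(1-N)$, where $N\in\so(q)$ has rank $2$ and $N^2=0$.
\item[(c)] The symmetric matrix $A=\frac12(U+U^t)$ has signature $(10,2)$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{coxeter} we have $\delta'=\delta P^{-1}$. So the matrices of the
numbers $\langle\delta'_i,\delta_j\rangle$ and
$\langle\delta'_i,\delta'_j\rangle$ are $P^{-t}B$ and
$P^{-t}BP^{-1}=P^{-t}-P^{-1}$. The $\delta'_i$ occur in decreasing order in
\eqref{twelve}, and this gives the formula in (a). It preserves $q$ because
$B$ is skew.

Put $M_j=T_1\cdots T_j$. Then $T_{\delta'_j}=M_jM_{j-1}^{-1}$, so the product
of the twelve transvections is $M_6^2=1$. For the sequence \eqref{twelve} we
therefore have $vU^{-1}u=0$, and $N=U^{-1}uv$ has rank $2$ and square zero. It
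lies in $\so(q)$, as $-N$ is the logarithm of $U^{-1}U^t$. This proves (b).

The substitution $\xi\mapsto P\xi$ shows that $U$ is congruent to
$\left(\begin{smallmatrix}P&B\\0&P\end{smallmatrix}\right)$. Hence the
signature of $A$ is twice that of the Hermitian matrix
$$
H=P+P^t+iB=2(P-cB),\qquad c=\tfrac{1-i}2.
$$
This depends only on the congruence class of $P$, so we may assume that the
sequence is $(\alpha,\beta,\alpha,\beta,\alpha,\beta)$. Apply \eqref{coxeter}
to its first $m$ terms. The $m$th leading principal minor of $H$ is then seen
to be
$$
2^m\det\bigl(1-c(1-M_m)\bigr)=2^m\det(\bar c+cM_m)=2^{m-1}\tr M_m .
$$
The traces of $M_1,\dots,M_6$ are $2,1,0,-1,-2,-2$. So the leading block of
size $2$ is positive definite, and that of size $3$ is positive semidefinite.
By interlacing of eigenvalues, the blocks of size $4$, $5$ and $6$ in turn
have exactly one negative eigenvalue. Thus $H$ has signature $(5,1)$.
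\end{proof}

Let $S$ be the exterior algebra on $e_1,\dots,e_6$, with the orthonormal basis
$e_I$, $I\subset\{1,\dots,6\}$. Let $e_i$ act on $S$ by exterior
multiplication and $f_i$ by contraction. Then $x^2=q(x)$ for $x\in V$, and the
transpose of the operator $x$ is the operator $Jx$. This realizes $\Spin(q)$
inside $\GL(S)$, and the map $\Spin(q)\to\SO(q)$ commutes with transposition.
We write $\tilde Y\in\End(S)$ for the image of $Y\in\so(q)$. By part (a) of
the lemma, the unipotent lift $\tilde U=\exp(\widetilde{\log U})$ of $U$ is
$$
\tilde U=\textstyle\bigwedge^\bullet(P)\circ\prod_{i<j}(1+B_{ij}f_if_j).
$$
It is an integral matrix whose diagonal entries are $1$.

\begin{lem}
\label{positive}
The matrix $G=\tilde U+\tilde U^t$ is positive semidefinite, and
$G\tilde U^{-1}G=0$.
\end{lem}

\begin{proof}
The matrix $A=U(1-N/2)$ lies in the identity component of $\SO(q)(\RR)$, and
$AN=U-U^t$ is skew. Write $A=gkg$ with $g=|A|^{1/2}$, so that $k$ is a
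symmetric involution. From $JAJ=A^{-1}$ we get $\log g\in\so(q)$ and $Jk=kJ$.
In particular $g$ has a symmetric lift $\tilde g\in\Spin(q)(\RR)$, and $k$
lies in the identity component too. With $N'=gNg^{-1}$ we have
$$
U=gk(1+N'/2)g,
$$
and $kN'$ is skew.

The $(-1)$-eigenspace $\Pi$ of $k$ is a $J$-stable plane, by Lemma
\ref{orthogonal}(c). Since $k$ is in the identity component, it has
determinant $1$ on each eigenspace of $J$. Hence $J$ acts on $\Pi$ by a scalar
$\epsilon=\pm1$.

Let $L$ be the image of $N'$. It is a totally isotropic plane for $q$. We have
$-JN'J=N'^t=-kN'k$, so $Jk$ commutes with $N'$ and preserves $L$. Therefore
$x^tky=x^tJ(Jky)=0$ for $x,y\in L$. This form is definite on $\Pi^\perp$, so
the orthogonal projection $L\to\Pi$ is bijective. It commutes with $Jk$, and
hence $Jk=-\epsilon$ on $L$.

Choose an orthogonal basis $x_1,x_2$ of $\Pi$ with $q(x_i)=\epsilon$, and let
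$l_i=x_i+y_i\in L$ with $y_i\in\Pi^\perp$. Then $Jy_i=-\epsilon y_i$. As $L$
is isotropic, the operators $x_1,x_2,y_1,y_2$ on $S$ anticommute pairwise, and
$$
x_i^2=\epsilon,\quad y_i^2=-\epsilon,\quad
x_i^t=\epsilon x_i,\quad y_i^t=-\epsilon y_i .
$$
So $x_1y_1$ and $x_2y_2$ are commuting symmetric involutions. The element
$\tilde k=x_1x_2$ lifts $k$ and is skew. The operator $\tilde N'$ is a real
multiple of $l_1l_2$. It has square zero, and $\tilde k\tilde N'$ is a real
multiple of
$$
x_1x_2l_1l_2=-(x_1l_1)(x_2l_2)=-(1+\epsilon x_1y_1)(1+\epsilon x_2y_2).
$$
This is $-4$ times an orthogonal projector. Now
$\tilde U=\pm\tilde g\tilde k(1+\tilde N'/2)\tilde g$, and consequently
$$
G=\pm\tilde g\,\tilde k\tilde N'\,\tilde g .
$$
Thus $G$ is semidefinite. It is positive because its diagonal entries are $2$.
Finally
$G\tilde U^{-1}G=\pm\tilde g\tilde k\tilde N'(1-\tilde N'/2)\tilde N'\tilde g=0$.
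\end{proof}

\section{Convolution on the affine line}
\label{line}

\subsection{Stokes multipliers}
\label{stokes}
Let $\Lambda\subset\CC$ be a finitely generated subgroup. Choose a real
direction which is not parallel to any non-zero element of $\Lambda$. Let
$\bL$ be a complex local system on the complement of
$c_1,\dots,c_n\in\Lambda$, and let $j$ be the inclusion of this complement.
Cut the plane along the half-lines that leave the $c_i$ in the chosen
direction. Let $\Psi$ be the space of sections of $\bL$ on the cut plane, and
let $T_i\in\GL(\Psi)$ be the monodromy around $c_i$. Projection along the
chosen direction gives $\Lambda$ two opposite translation invariant total
orders. We use the one for which $c_1<\dots<c_n$ makes $T_1\cdots T_n$ the
monodromy along a large circle.

Put $\Phi_i=(1-T_i)\Psi$. Let $u_i=1-T_i:\Psi\to\Phi_i$, and let
$v_i:\Phi_i\to\Psi$ be the inclusion. We regard $\Phi=\bigoplus\Phi_i$ as a
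$\Lambda$-graded space, with $\Phi_i$ in degree $c_i$. Let $S_+$ be the block
upper unitriangular matrix with the blocks $u_iv_j$ for $i<j$, and put
$S_-=S_+-uv$. We call $(\Phi,S_+,S_-)$ the \emph{Stokes datum} of $\bL$. We
need three known facts about algebraic $\mathcal D$-modules on the affine line.

\begin{itemize}
\item[(F1)] Consider the connections on $\GG_m$ which are regular at $0$ and
have linear exponential factors at $\infty$, with coefficients in $\Lambda$.
The two Stokes multipliers identify their tensor category with that of the
triples $(\Phi,S_+,S_-)$ in which $\Phi$ is a finite-dimensional
$\Lambda$-graded space, $S_+$ is block upper unitriangular, and $S_-$ is block
lower triangular and invertible. Morphisms are the graded maps commuting with
$S_\pm$, and tensor products are formed componentwise. See \cite{malgrange},
\cite[Chapter 9]{vdPS} and \cite[\S2]{KKP}.
\item[(F2)] Take the regular holonomic module with solution complex
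$j_*\bL[1]$. Its Fourier transform restricts on $\GG_m$ to such a connection,
and the associated triple is the Stokes datum of $\bL$. This is Malgrange's
theorem \cite[Chapitre XII]{malgrange}, in the form of the main theorem of
\cite{DHMS}.
\item[(F3)] The Fourier transform is an exact equivalence, and it takes
additive convolution to the tensor product \cite[\S12.2]{katz}.
\end{itemize}

\subsection{A pencil of curves}
\label{pencil}
Let $z_1,\dots,z_6\in\CC$ be such that the $64$ numbers
$$
s_I=\tfrac12\Bigl(\sum_{i\in I}z_i-\sum_{i\notin I}z_i\Bigr)
$$
are distinct. Let $\Lambda$ be the group generated by the $z_i/2$. After
changing signs and renumbering we have
$-z_6<\dots<-z_1<z_1<\dots<z_6$. These twelve points belong to the finite set
$Z=\{s_I+s_{I'}\}$.

Suppose that $\pi:C\to\PP^1$ is a connected finite Galois cover with group
$\Gamma$, unramified outside the $s_I$. For $z\in\CC-Z$ we put
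\begin{equation}
\label{fibre}
C_z=\{(c,c')\in C\times C\mid\pi(c')=z-\pi(c)\}.
\end{equation}
Through $w=\pi(c)$ this is a $\Gamma\times\Gamma$-cover of $\PP^1$, branched
in the disjoint sets $\{s_I\}$ and $\{z-s_I\}$. It is a smooth connected
projective curve. The groups $H_1(C_z,\QQ)$ form a local system $\bH$ on
$\CC-Z$.

\begin{lem}
\label{additive}
Let $\bW$ be a local system with fibre $\ZZ^2$ on $\CC-\{\pm z_i\}$. Assume
that its monodromies around $-z_6,\dots,z_6$ are the transvections of a
sequence \eqref{twelve}, with $(\delta_1,\dots,\delta_6)$ admissible. Then
there is a cover $\pi$ as above such that $\bW_\QQ$ embeds into $\bH$.
\end{lem}

\begin{proof}
By Lemma \ref{positive}, $G$ makes $\ZZ^{64}/\ker G$ into a positive definite
lattice. The images $r_I$ of the $e_I$ have $(r_I,r_I)=2$. So the reflections
$x\mapsto x-(r_I,x)r_I$ generate a finite group $\Gamma$. Let $\bS$ be the
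complex local system on $\CC-\{s_I\}$ whose monodromy around $s_I$ is the
reflection in $r_I$. Let $\pi:C\to\PP^1$ be the corresponding $\Gamma$-cover.

Define $h\in\so(q)_\CC$ by $he_i=z_ie_i$ and $hf_i=-z_if_i$. Then
$\tilde he_I=s_Ie_I$. We grade $V_\CC$ and $S_\CC$ by these eigenvalues. The
operator $\log U$ strictly lowers degrees, and so does its image in
$\End(S_\CC)$. Hence $\tilde U$ is upper unitriangular when the $e_I$ are
ordered like the $s_I$. For $\bS$ we have $uv=G$. So the Stokes data of
$\bW_\CC$ and of $\bS$ are
$$
(V_\CC,U,U^t)\qquad\text{and}\qquad(S_\CC,\tilde U,-\tilde U^t).
$$
The equation $G\tilde U^{-1}G=0$ says that $v\tilde U^{-1}u=0$ for $\bS$. By
\eqref{coxeter} the cover $\pi$ is unramified at $\infty$.

As a representation of $\Spin(q)$, the space $V$ is a direct summand of
$\End(S)\cong S\otimes S$. Therefore the first Stokes datum is a direct
summand of the tensor square of the second. The local system $\bW_\CC$ is
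irreducible and not constant. So the Fourier transform attached to it is a
simple module with non-zero restriction to $\GG_m$, and such a module is
determined by its restriction. By (F1)--(F3) it follows that $j_*\bW_\CC[1]$
is a constituent of the perverse cohomology of the convolution
$$
R\,\mathrm{sum}_!\bigl(j_*\bS[1]\boxtimes j_*\bS[1]\bigr).
$$
Now $j_*\bS$ is a direct summand of a sum of copies of $\pi_*\CC$. Thus over
$\CC-Z$ we find $\bW_\CC$ as a subquotient of one of the local systems
$H^i_c(C_z^\circ,\CC)$, where $C_z^\circ$ is $C_z$ without the points over
$w=\infty$. Both $H^2_c(C_z^\circ)$ and the kernel of
$H^1_c(C_z^\circ)\to H^1(C_z)$ are constant. Hence $\bW_\CC$ is a subquotient
of $\bH_\CC$. The latter is semisimple \cite[4.2.6]{hodge2}, so
$\Hom(\bW_\QQ,\bH)\ne0$.
\end{proof}

\section{A domination theorem}
\label{domination}

Let $E$ be the elliptic curve $\wp'^2=4\wp^3-g_2\wp-g_3$, with its
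uniformizing coordinate $z$. For polynomials $a,b$ of degree at most $2$ and
$3$, we consider the surface
\begin{equation}
\label{even}
X:\quad y^2=x^3+a(\wp(z))x+b(\wp(z))
\end{equation}
over $E$. It depends on a point $(g_2,g_3,a,b)\in\CC^9$. Put
$\Delta=4a^3+27b^2$.

\subsection{Clustered singular fibres}

\begin{lem}
\label{cluster}
There is a non-empty subset of $\CC^9$, open in the usual topology, on which
$X$ is dominated by the square of a curve.
\end{lem}

\begin{proof}
\emph{The open set.} Fix $E$, and choose $a,b$ so that $\Delta$ has six
distinct roots $t_i$. The functions $t\mapsto(t_i+t)^{-1/2}$ are linearly
independent. So after a translation of the variable we may assume that the
$t_i$ are non-zero and that the $64$ sums $\sum\pm t_i^{-1/2}$ are distinct.
Now replace $a(t),b(t)$ by $a(\varepsilon^2t),b(\varepsilon^2t)$ with
$\varepsilon>0$ small. The minimal model of $X$ then has twelve nodal fibres,
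over points $\pm z_i$ with $z_i\sim\varepsilon t_i^{-1/2}$. All its other
fibres are smooth, including the one over $z=0$.

Let $D$ be the closed disc around $0$ of radius
$R=\varepsilon(1+\sum|t_i|^{-1/2})$. For small $\varepsilon$ the following
conditions hold, and they remain true nearby in $\CC^9$:
\begin{itemize}
\item the $s_I$ are distinct, and the $s_I$ and the $\pm z_i$ lie in the
interior $D^\circ$;
\item the disc $10D$ embeds into $E$;
\item $\wp$ maps $E-D^\circ$ into a disc that contains no root of $\Delta$.
\end{itemize}
Let $\bW$ be the local system of the groups $H_1(X_z,\ZZ)$. By the last
condition it is constant outside $D^\circ$. Let $\bW^\flat$ be the local
system on $\CC-\{\pm z_i\}$ which equals $\bW$ on $D$ and is constant outside
$D^\circ$.

\emph{The monodromy.} We check that Lemma \ref{additive} applies to
$\bW^\flat$. Order the points as in \S\ref{pencil}. By the Picard--Lefschetz
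formula, the monodromy $T_i$ around $z_i$ is a transvection $T_{\delta_i}$,
for the appropriate sign of the intersection form. The points $z_1,\dots,z_6$
lie in an open half of $D$. The function $\wp$ maps this half isomorphically
onto a simply connected domain containing all roots of $\Delta$. So
$\delta_1,\dots,\delta_6$ are the vanishing cycles of the pencil
$y^2=x^3+a(t)x+b(t)$ along a distinguished system of paths. The pairs $(a,b)$
for which $\Delta$ has six distinct roots form a connected set, and any two
distinguished systems are related by Hurwitz moves. For $y^2=x^3-3x+2t^3$ the
segments from $0$ to the sixth roots of unity give the sequence
$(\alpha,\beta,\alpha,\beta,\alpha,\beta)$. Hence
$(\delta_1,\dots,\delta_6)$ is admissible.

The map $z\mapsto-z$ preserves $\bW^\flat$ and its trivialization outside $D$.
So the monodromy around $-z_j$ is the monodromy around $z_j$, approached from
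the opposite direction. Moving the base point past $z_{j+1},\dots,z_6$ and
using $T_1\cdots T_6=-1$, we find that it equals
$$
(T_{j+1}\cdots T_6)^{-1}T_j(T_{j+1}\cdots T_6)
=(T_1\cdots T_{j-1})T_j(T_1\cdots T_{j-1})^{-1}=T_{\delta'_j}.
$$
We thus obtain a $\Gamma$-cover $\pi:C\to\PP^1$ and an embedding
$\bW^\flat_\QQ\subset\bH$.

\emph{Passage from $\PP^1$ to $E$.} Fix a trivialization of $\pi$ over
$\PP^1-D^\circ$. Let $\pi_E:C_E\to E$ be the $\Gamma$-cover which equals $\pi$
over $D$ and is trivial over $E-D^\circ$. For $z\in E-Z$ define
$C_{E,z}\subset C_E\times C_E$ as in \eqref{fibre}, using the group law of
$E$. These smooth connected curves give a local system $\bH_E$ with fibres
$H_1(C_{E,z},\QQ)$. We claim that $\Hom(\bW_\QQ,\bH_E)\neq0$.

Suppose first that $|z|<3R$. The parts of $C_z$ and of $C_{E,z}$ over the disc
$|w|\le5R$ are the same surface with boundary $\Sigma_z$, and both covers are
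trivial outside this disc. So $C_z$ is obtained from $\Sigma_z$ by attaching a
disc to each boundary circle, and $C_{E,z}$ by attaching a one-holed torus.
The boundary circles are null-homologous in $C_{E,z}$. Therefore
$H_1(\Sigma_z)\to H_1(C_{E,z})$ factors through the quotient $H_1(C_z)$. This
gives a map of local systems
$$
\iota:\bH\to\bH_E\qquad\text{over }\{|z|<3R\}-Z.
$$
It preserves intersection numbers, so it is injective.

Suppose next that $z\notin2D$, either in $\CC$ or in $E$. Then the discs $D$
and $z-D$ are disjoint. The part of $C_z$, or of $C_{E,z}$, above them is
$$
\bigl(\pi^{-1}(D)\times\Gamma\bigr)\sqcup\bigl(\Gamma\times\pi^{-1}(D)\bigr),
$$
which does not depend on $z$. Let $M$ be its first rational homology group.
The constant local system $M$ maps to $\bH$ over $\CC-2D$, and to $\bH_E$ over
$E-2D$. On the annulus $2R<|z|<3R$ these two maps are compatible with $\iota$.

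Every flat section $\gamma$ of $\bH$ over $\CC-2D$ comes from $M$. To see
this, note that the rest of $C_z$ consists of $|\Gamma|^2$ annuli. Let
$\kappa$ run through their core circles. These are the vanishing cycles for
$z\to\infty$. Indeed $\pi$ is unramified at $\infty$, and near
$w=w'=\infty$ the equation $w+w'=z$ reads
$$
(w^{-1}-z^{-1})(w'^{-1}-z^{-1})=z^{-2}.
$$
So the monodromy around $z=\infty$ is
$\gamma\mapsto\gamma\pm2\sum_\kappa(\gamma\cdot\kappa)\kappa$. If $\gamma$ is
invariant, intersecting with $\gamma$ gives
$\sum_\kappa(\gamma\cdot\kappa)^2=0$. Then all $\gamma\cdot\kappa$ vanish, and
$\gamma$ comes from $M$.

Over $\CC-2D$ the local system $\bW^\flat_\QQ$ is constant, so its embedding
into $\bH$ lifts to a constant map into $M$. Composing this with $M\to\bH_E$,
we get a map $\bW_\QQ\to\bH_E$ over $E-2D$. On the annulus it agrees with the
restriction of $\iota$ to $\bW_\QQ^\flat$. The two maps glue, and the claim
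follows.

\emph{The rational map.} By the theorem of the fixed part
\cite[\S4.1]{hodge2}, the space $\Hom(\bW_\QQ,\bH_E)$ carries a Hodge
structure of weight $0$. The evaluation map
$$
\bW_\QQ\otimes\Hom(\bW_\QQ,\bH_E)\to\bH_E
$$
is a morphism of variations of Hodge structure. It is injective because $\bW$
is absolutely irreducible. Only the types $(-1,0)$ and $(0,-1)$ occur in
$\bH_E$, and both occur in $\bW$. Hence $\Hom(\bW_\QQ,\bH_E)$ has type
$(0,0)$. By \cite[4.4.3]{hodge2} and duality, there is a surjective
homomorphism from the Jacobian of $C_{E,\eta}$ onto $X_\eta$, where $\eta$ is
the generic point of $E$. Choose a divisor $\mathfrak d$ of degree $d>0$ on
$C_{E,\eta}$, and map this curve to its Jacobian by $c\mapsto dc-\mathfrak d$.
The image generates the Jacobian, so $C_{E,\eta}\to X_\eta$ is not constant.
As $C_{E,\eta}$ is the generic fibre of $\pi_E+\pi_E$, we have found a
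dominant rational map $C_E\times C_E\dashrightarrow X$.
\end{proof}

\subsection{Specialization}
The next lemma is a standard application of a theorem of Abhyankar.

\begin{lem}
\label{specialize}
Let $\mathcal X\to\mathbb A^n_\QQ$ be a flat morphism of finite type whose
geometric fibres are integral surfaces. Assume that the fibre over one complex
point with algebraically independent coordinates is dominated by a product of
curves. Then so is the fibre $X_0$ over any complex point.
\end{lem}

\begin{proof}
Lift the given point to a point of $\mathbb A^n(\CC[[t]])$ whose coordinates
are algebraically independent over $\QQ$. Let $X_K$ be the fibre over
$K=\CC((t))$. An algebraic closure of $K$ is isomorphic to $\CC$, by an
isomorphism taking the lifted point to the point in the hypothesis. So after
replacing $t$ by a root, there are curves $C_1,C_2$ over $K$ with regular
semistable models $\mathcal C_1,\mathcal C_2$, and there is a finite extension
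$K(X_K)\subset K(C_1\times C_2)$.

The special fibre defines a discrete valuation of $K(X_K)$ with residue field
$\CC(X_0)$. Extend it to $K(C_1\times C_2)$. The new residue field $F$ is
finite over $\CC(X_0)$, so it has transcendence degree $2$. The only
singularities of $\mathcal C_1\times_{\CC[[t]]}\mathcal C_2$ are ordinary
double points. Blowing them up gives a regular proper model, in which every
component of the special fibre is birational to a product of curves. By
Abhyankar's theorem \cite[VI.1]{kollar}, a divisorial valuation whose centre
on a regular scheme is not a divisor has a ruled residue field. Hence $F$ is
the function field of one of these components, or of a ruled surface. In both
cases it is the function field of a product of curves.
\end{proof}

\begin{thm}
\label{main}
Let $E$ be a complex elliptic curve, and let $a,b$ be polynomials of degree at
most $2$ and $3$. Then the surface $X$ of \eqref{even} is dominated by a
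product of curves. The same holds for $X\times_EE'$, for every isogeny
$E'\to E$.
\end{thm}

\begin{proof}
The open set of Lemma \ref{cluster} contains a point with algebraically
independent coordinates. So Lemma \ref{specialize} gives a dominant map
$C_1\times C_2\dashrightarrow X$. Its composite with $X\to E$ has the form
$\pi_1+\pi_2$ with morphisms $\pi_i:C_i\to E$, as does every rational map from
a product of curves to an elliptic curve. Let $C'_i$ be a component of
$C_i\times_EE'$. Addition in $E'$ defines a generically finite map
$C'_1\times C'_2\dashrightarrow X\times_EE'$, whose target is irreducible.
\end{proof}

\section{The converse}
\label{necessity}

Let $X\to E$ be a relatively minimal elliptic surface with a section over a
curve of genus one. Assume that it has exactly twelve singular fibres, all of
type $I_1$. Its Hodge bundle $\mathcal L$ then has degree $1$. We take for the
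origin of $E$ the point $o$ with $\mathcal L\cong\mathcal O(o)$. The
Weierstrass coefficients are functions with poles of order at most $4$ and $6$
at $o$, and this gives the equation \eqref{general}. Let $\bW$ again be the
local system of the groups $H_1(X_z,\ZZ)$. It is absolutely irreducible, since
$\bW_\CC$ is semisimple of rank $2$ and the monodromy contains a transvection.

\begin{lem}
\label{lift}
Let $\tau$ be an automorphism of the curve $E$. Every isomorphism
$\bW_\CC\cong\tau^*\bW_\CC$ is, up to a scalar, induced by an automorphism of
$X$ that covers $\tau$ and preserves the section. If such an isomorphism
exists, then $\tau(o)=o$.
\end{lem}

\begin{proof}
The group $\Hom(\bW,\tau^*\bW)$ has rank one, so it is of type $(0,0)$. A
generator is induced by an isogeny $X\to\tau^*X$ with cyclic kernel. If the
kernel is not trivial, then $X$ has a quotient $X'$ by a subgroup of prime
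order $m$. At a fibre of type $I_1$ there is only one subgroup of order $m$
that is stable under the local monodromy, and the quotient has type $I_m$. So
the Hodge bundle of $X'$ has degree $m$. This is impossible, since an isogeny
of semistable elliptic surfaces in characteristic zero identifies their Hodge
bundles. Hence $X\cong\tau^*X$. It follows that
$\tau^*\mathcal L\cong\mathcal L$, which means $\tau(o)=o$.
\end{proof}

We use the following results on convolution. Let $\mathcal P$ be a semisimple
complex perverse sheaf on $E$, and let $\bL$ be a very general unitary local
system of rank one.
\begin{itemize}
\item[(T1)] Modulo objects of Euler characteristic zero, $\mathcal P$
generates a semisimple Tannakian category under convolution, with fibre
functor $\omega=H^0(E,-\otimes\bL)$. Its objects of dimension one are
skyscraper sheaves \cite{KW}. We write $\mathcal G$ for its Tannaka group.
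\item[(T2)] The objects on which $\mathcal G^\circ$ acts trivially are sums of
skyscraper sheaves. Consequently $\mathcal G^\circ$ acts irreducibly on every
simple object that is not isomorphic to a non-trivial translate of itself. See
\cite{weissauer} and \cite[\S3]{JKLM}.
\item[(T3)] If $\mathcal P$ underlies a sum of polarizable pure Hodge modules,
then the Hodge decomposition of $\omega(\mathcal P)$ is given by a cocharacter
that normalizes $\mathcal G$ \cite[\S1.3 and \S2]{KLM}.
\end{itemize}

\begin{thm}
\label{converse}
A surface \eqref{general} with twelve nodal fibres is dominated by a product
of curves if and only if $\lambda=\mu=\nu=0$.
\end{thm}

\begin{proof}
One direction is Theorem \ref{main}. Conversely, let
$C_1\times C_2\dashrightarrow X$ be dominant, with $C_i$ smooth and
projective, and write the induced map to $E$ as $\pi_1+\pi_2$. Both $\pi_i$
are finite. Otherwise one fixed curve would dominate almost all fibres of $X$,
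whose $j$-invariant is not constant. Put $\mathcal P_i=\pi_{i*}\CC[1]$ and
$\mathcal W=j_*\bW_\CC[1]$. The general fibre of $\pi_1+\pi_2$ dominates the
corresponding fibre of $X$. By the decomposition theorem $\mathcal W$ is
therefore a direct summand of $\mathcal P_1*\mathcal P_2$. So the group
$\mathcal G$ of $\mathcal P=\mathcal P_1\oplus\mathcal P_2\oplus\mathcal W$
acts faithfully on $\omega(\mathcal P_1\oplus\mathcal P_2)$.

Let $h$ be the endomorphism of $\omega(\mathcal P)$ that is multiplication by
$r$ on the part of type $(r,s)$. By (T3) it normalizes $\Lie\mathcal G$. On
$\omega(\mathcal P_i)=H^1(C_i,\pi_i^*\bL)$ its eigenvalues lie in $\{0,1\}$.
Hence
\begin{equation}
\label{three}
\text{the eigenvalues of $\operatorname{ad}h$ on $\Lie\mathcal G$ lie in
$\{-1,0,1\}$.}
\end{equation}
The space $W=\omega(\mathcal W)=H^2(X,\bL)$ has dimension $12$. Its part of
type $(2,0)$ is $H^0(E,\mathcal L\otimes\bL)$, which is a line, and similarly
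for $(0,2)$. So $h$ has the eigenvalues $2,1,0$ on $W$, with multiplicities
$1,10,1$.

Let $\fg$ be the derived algebra of the image of $\Lie\mathcal G$ in
$\End(W)$. It is semisimple, and it acts irreducibly by Lemma \ref{lift} and
(T2). The operator $h-1$ on $W$ normalizes $\fg$ and has trace zero, so it
lies in $\fg$.

Suppose that $\fg$ is not simple. Then $W=W'\otimes W''$ with factors of
dimension at least $2$, and $h-1=h'\otimes1+1\otimes h''$. The largest and the
smallest eigenvalue of $h$ on $W$ are simple and differ by $2$. This forces
each of $h'$ and $h''$ to have just two eigenvalues, both simple. Then
$\dim W=4$, which is false. So $\fg$ is simple. The simple Lie algebras with
an irreducible representation of dimension $12$ are $\mathfrak{sl}_2$,
$\mathfrak{sl}_{12}$, $\mathfrak{sp}_{12}$ and $\so_{12}$. In the first case
$h$ would have twelve different eigenvalues. In the next two
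$\operatorname{ad}h$ would have the eigenvalue $2$, against \eqref{three}.
Thus $\fg=\so_{12}$.

The $\fg$-invariants in $\Sym^2W$ now form a $\mathcal G$-stable line. By
(T1), the symmetric part of $\mathcal W*\mathcal W$ contains a skyscraper
sheaf, say at $c\in E$. Put $\tau(z)=c-z$. The stalk of
$\mathcal W*\mathcal W$ at $c$ in degree $0$ is
$H^2(E,j_*\bW_\CC\otimes\tau^*j_*\bW_\CC)$. This is dual to the space of flat
pairings $Q_z:\bW_z\times\bW_{c-z}\to\CC$. The exchange of the two factors
preserves the orientation of $E$, and it introduces a sign because both
factors sit in degree $-1$. So there is a non-zero flat pairing with
$$
Q_z(v,w)=-Q_{c-z}(w,v).
$$
By Lemma \ref{lift} we have $c=o$, and we may assume that
$Q(v,w)=\langle\theta v,w\rangle$ for an automorphism $\theta$ of $X$ that
covers $z\mapsto-z$ and preserves the section. As $\theta$ preserves the
intersection form of the fibres,
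$$
\langle\theta v,w\rangle=\langle v,\theta w\rangle
=\langle\theta v,\theta^2w\rangle .
$$
Therefore $\theta^2=1$. In the coordinates of \eqref{general} we have
$\theta(z,x,y)=(-z,\zeta^2x,\zeta^3y)$ with a constant $\zeta$, and
$z\mapsto-z$ multiplies the two Weierstrass coefficients by $\zeta^4$ and
$\zeta^6$. The equation $\theta^2=1$ gives $\zeta^4=\zeta^6=1$. So both
coefficients are even functions, that is, $\lambda=\mu=\nu=0$.
\end{proof}

\begin{rem}
The modulus of $E$ and the seven coefficients of $a$ and $b$, taken up to
scaling, give $7$ parameters. So the dominated surfaces form an irreducible
locus of codimension $3$ in the moduli space.
\end{rem}

\section{K3 surfaces of Picard number ten}
\label{surfaces}

\begin{thm}
\label{Kthree}
Every surface \eqref{kthree} is dominated by a product of curves. Those whose
discriminant has $18$ distinct roots are birational to K3 surfaces, and they
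form an irreducible family with $7$ moduli. The very general member has Picard
number $10$, and its rational transcendental lattice $T$ satisfies
$\End_{\mathrm{Hdg}}(T)=\QQ$.
\end{thm}

\begin{proof}
By Lemma \ref{specialize} it suffices to prove the first assertion for general
coefficients. Then $\varphi=p/\ell^2$ is a map $\PP^1\to\PP^1$ of degree $3$
with four simple branch points, one of which is $\infty$. The surface is
birational to
$$
y^2=x^3+a(\varphi(t),1)x+b(\varphi(t),1).
$$
Let $E\to\PP^1$ be the double cover with the same branch points. If we put the
origin over $\infty$, this map is $\wp$ plus a constant. The normalization
$E'$ of the fibre product of the two covers is connected, and it is \'etale
over $E$. The pull-back of our surface to $E'$ is thus of the form
$X\times_EE'$ with $X$ as in \eqref{even}. Theorem \ref{main} applies.

If the discriminant has $18$ distinct roots, there are $18$ nodal fibres and a
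fibre of type $I_0^*$ at $t=\infty$. So the minimal model is a K3 surface. For
general $a,b$ the rational elliptic surface $y^2=x^3+a(s,1)x+b(s,1)$ has six
nodal fibres and one of type $I_0^*$, so its Mordell--Weil rank is $4$. Pull
back its sections by $\varphi$. The Shioda--Tate formula shows that the Picard
number is at least $2+4+4=10$. On the other hand the family contains
$$
y^2=x^3+x+t^9 .
$$
The automorphism $(x,y,t)\mapsto(-x,iy,e^{2\pi i/18}t)$ multiplies the form
$dx\wedge dt/y$ by a primitive $36$th root of unity. So the transcendental
lattice of this member has rank at least $12$. By semicontinuity the very
general member has Picard number $10$.

To count moduli, normalize a general member so that $\ell=t$ and
$p=t^3+ct+d$. This leaves $9$ parameters. A two-dimensional torus acts on them
by rescaling $t$ and $(x,y)$, with finite generic stabilizer. We claim that
each isomorphism class consists of countably many orbits. A K3 surface has
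only countably many elliptic fibrations with a section. For a given fibration
there are finitely many choices for the field $\CC(\varphi)$, because it lies
between $\CC(j)$ and $\CC(t)$. The point $t=\infty$ is marked by the fibre
$I_0^*$, and $t=0$ is the other point in its fibre under $\varphi$. This
determines $t$ up to scaling. It then determines $\varphi=t+c/t+d/t^2$, and
finally $a,b$ up to scaling. So there are $7$ moduli, and by the Torelli
theorem the periods fill a set of dimension $7$.

The algebra $\End_{\mathrm{Hdg}}(T)$ is a number field \cite{zarhin}. If it is
larger than $\QQ$, then the period lies in an eigenspace of dimension at most
$6$ of a rational endomorphism of $T$. Such periods lie in countably many
projective spaces of dimension at most $5$, which the very general member
avoids.
\end{proof}

\end{document}
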